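# Isoradial universality without periodicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every isoradial graph carries a canonical random-cluster model, whose scaling limit is expected not to depend on the graph. This is known for cluster weight $q=2$, and for bi-periodic graphs when $1\le q\le4$. We prove it for all $1\le q\le 4$ and all isoradial graphs with bounded angles, both for loops and for crossing events. Combined with a recent preprint on the square lattice, this gives convergence to the conformal loop ensemble and Cardy's formula on all these graphs, Penrose tilings included. The proof turns an arbitrary graph into the square lattice one train-track at a time, and computes the effect of each train-track to first order.

## 1 Introduction

An *isoradial graph* $\mathsf G$ is obtained from a tiling of the plane by rhombi of side $1$ by colouring the vertices alternately primal and dual, and drawing the primal diagonal of each rhombus. We use the same letter for the graph and the tiling, and call them *$\varepsilon$-bounded* if all rhombus angles lie in $[\varepsilon,\pi-\varepsilon]$. For $1\le q\le4$, the canonical *random-cluster model* on $\mathsf G$ gives a set $\omega$ of open edges the weight
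$$q^{\#\text{clusters}}\prod_{e\in\omega}y_e,\qquad y_e=\sqrt q\,\frac{\sin(\lambda\theta_e)}{\sin(\lambda(\pi-\theta_e))},\qquad \lambda=\frac1\pi\arccos\frac{\sqrt q}2 .$$
Here $\theta_e$ is the rhombus angle at the endpoints of $e$, and $q=4$ is understood as a limit. The case $q=1$ is bond percolation, while $q=2,3,4$ represent the Ising and Potts models. The square tiling $\mathbb L$ gives the critical model on the square lattice.

These weights come from Baxter's $Z$-invariance [Bax, Ken04]. They are expected to compensate exactly for the irregularity of the graph, so that all isoradial graphs have the same scaling limit; see the survey [Gri14]. Chelkak and Smirnov [CS] proved universality for $q=2$ on all graphs with bounded angles. For other values of $q$, crossing estimates and arm exponents were transferred between graphs by Grimmett–Manolescu [GM] and Duminil-Copin–Li–Manolescu [DLM]. Universality of the scaling limit itself was obtained for rectangular lattices by Duminil-Copin, Kozlowski, Krachun, Manolescu and Oulamara [DKKMO], and then for bi-periodic graphs by Hansen and Manolescu [HM].

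Periodic graphs are a small part of the family described by Kenyon and Schlenker [KS]. A general member has no translation symmetry, its local patterns have no frequencies, and each of its train-tracks may have its own angle. We show that none of this affects the scaling limit.

The *loops* of a configuration are the interfaces between primal and dual clusters, oriented with the primal side on the left. We compare them in the uniform distance up to reparametrization. For a homeomorphism $\psi$ of the plane and $|t|<1$, set $\mathcal Q_t=\psi([-1-t,1+t]\times[-1+t,1-t])$. A crossing of $\mathcal Q_t$ joins its left and right sides, and becomes harder as $t$ grows.

**Theorem 1.** *Fix $q\in[1,4]$ and $\varepsilon>0$, and let $(\mathsf G_n)$ be any sequence of $\varepsilon$-bounded isoradial graphs. The random-cluster configurations on $\frac1n\mathsf G_n$ and $\frac1n\mathbb L$ can be coupled so that, for every $r>0$, every $\psi$ and every $t>t'$, the following hold with probability tending to $1$.*

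1. *There is a partial matching between their loops which covers all loops of diameter at least $r$ contained in $B(0,1/r)$, and matched loops are within distance $r$.*
2. *If one configuration has an open crossing of $\mathcal Q_t$, the other has an open crossing of $\mathcal Q_{t'}$.*

The preprint [OAI] states that, for $1\le q\le4$, the loops on $\frac1n\mathbb L$ converge to the nested whole-plane $\mathrm{CLE}_\kappa$ with $\kappa=4\pi/\arccos(-\sqrt q/2)$. It also gives Cardy's formula in Jordan quadrilaterals for $q=1$. See also [ADHLM] for $q=4$. Theorem 1 does not use these results. Together with them and the continuity of the conformal modulus of $\mathcal Q_t$, it gives the following.

**Corollary 2.** *Let $\mathsf G$ be any isoradial graph with bounded angles. For $1\le q\le4$, the loops on $\frac1n\mathsf G$ converge to $\mathrm{CLE}_\kappa$. For $q=1$, crossing probabilities converge to Cardy's formula.*

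To prove Theorem 1, we open small square-lattice *zones* around finitely many marked points. By $Z$-invariance, a train-track affects the topology of the loops around these points only when it passes through a zone. We show that each such passage costs $o(1/n)$, whatever the rest of the graph, and that $O(n)$ insertions and deletions of train-tracks lead to the square lattice.

Treating train-tracks and their angles as the primary, movable data is the viewpoint of [KS] and of Boutillier–Cimasoni–de Tilière [BCdT]. Track exchanges come from [GM]. From [DKKMO] we take the ideas of recording homotopy classes, of using small clusters ("nails") as punctures, and of obtaining their drift from a half-plane incipient infinite cluster. We also use the universality theorem of that paper to identify the drift. The new points are the zones, the estimate for a single train-track in an arbitrary environment, and the combinatorial reduction.

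The sections are arranged as follows.

- Section 2 is combinatorial. It ends with the reduction to the square lattice.
- Section 3 collects the properties of the model that we need.
- Section 4 computes the effect of one train-track.
- Section 5 proves Theorem 1.

## 2 Rhombic tilings and train-tracks

This section contains two combinatorial tools: a way to regularize a tiling by flips, and a way to change its train-tracks while keeping given vertices almost in place.

### 2.1 General definitions

A *tiling* is an edge-to-edge tiling of the plane, or of a simple polygon, by unit rhombi. A *zonogon* is a tiled convex polygon. We write $\mathbb L(\alpha)$ for the tiling with vertex set $\mathbb Z+e^{i\alpha}\mathbb Z$, so that $\mathbb L=\mathbb L(\pi/2)$.

A *train-track* is a maximal chain of rhombi glued along parallel sides, drawn as a curve. Train-tracks are simple, and two of them cross at most once [KS]. More generally, an *arrangement* is a finite family of simple arcs in a disc, with distinct endpoints on the boundary and no triple points, any two of which cross at most once. The *label* of a chamber records on which side of each arc it lies.

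The chambers of the train-tracks are the vertices of the tiling. A *flip* moves an arc across a triangular chamber, that is, it retiles a hexagon made of three rhombi.

### 2.2 Flips with fixed vertices

The first lemma is a relative form of a classical fact; compare [Ken93, HS].

**Lemma 3.** *Two arrangements $A,A'$ whose arcs have the same endpoints are related by flips which never destroy a label occurring in both.*

*Proof.* We use induction on the number of arcs. Remove an arc $t$, relate the remaining arrangements by flips, and perform these flips in $A$. If $t$ crosses a triangle about to be flipped, first move it across the corner that it cuts off. Only chambers inside that triangle are destroyed. We may therefore assume that $A$ and $A'$ differ in a single arc, $t$ or $t'$.

The arcs $t,t'$ cross the same arcs in the same directions. Take an innermost lens between them. Every arc entering it through one side leaves through the other. If the lens contains no crossing, remove it by an isotopy. Otherwise it contains a triangular chamber adjacent to $t$, as does every non-trivial wiring diagram, and we flip this chamber.

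Let $a,b$ be the other sides of this triangle, in the order met by $t$. Then $t'$ meets $b$ before $a$. So $t'$ does not visit the chamber of $A\setminus\{t\}$ containing the triangle. As the triangle lies on opposite sides of $t$ and $t'$, its label does not occur in $A'$. Repeating these operations moves $t$ to $t'$. ∎

**Lemma 4.** *Let $\Omega$ be a tiled simple polygon with $L$ boundary edges, let $a,b$ be interior vertices, and let $M\ge3$. Flips preserving $a$ and $b$ lead to a tiling in which all but $C(M)$ of the vertices of degree different from $4$ are within distance $\lceil L/M\rceil$ of $\partial\Omega$.*

*Proof.* Divide $\partial\Omega$ into $M$ intervals of at most $\lceil L/M\rceil$ edges. Consider train-tracks up to homotopy in $\Omega\setminus\{a,b\}$, with endpoints sliding in their intervals. Two train-tracks cross at most once, so they are homotopic if they join the same intervals and leave $a,b$ on the same sides. There are thus at most $4M^2$ classes.

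Choose a hyperbolic structure with geodesic boundary in which $a,b$ are cusps and the intervals are shrunk to ideal vertices. Each non-trivial class contains a geodesic. Next to each interval reserve a *box*, a small horoball neighbourhood that these geodesics enter only at their ends. Perturb the geodesics to avoid triple points and the boundary.

Redraw the train-tracks of each class as parallel copies of its geodesic, ordered like their endpoints at one end. Inside the boxes, join these copies to the true endpoints by chords. Trivial classes become single chords.

In the universal cover, two lifts of new arcs meet at most once. Indeed, if their geodesics have no common end, they meet only where the geodesics do. If the geodesics have one common end, the lifts meet only in that box. If the geodesics coincide, they meet only in one of the two boxes.

Hence two lifts meet only if their endpoints are linked, in which case the old lifts meet too. So the new arcs form an arrangement. The labels of $a,b$ are unchanged, and Lemma 3 applies.

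A chamber meeting a box is within distance $\lceil L/M\rceil$ of the boundary. Any other chamber is either a quadrilateral between parallel copies, or one of the boundedly many regions cut out by the geodesics. ∎

### 2.3 Inserting and deleting train-tracks

Let $\mathcal A$ be the abelian group generated by symbols $[u]$, for unit vectors $u$, with relations $[-u]=-[u]$. Summing steps along paths lifts the vertices of a tiling to $\mathcal A$, up to a common translation. Write $d(u)=-d(-u)$ for the coefficients of $d\in\mathcal A$. Its *positive support* is $\{u:d(u)>0\}$, and $\|d\|$ is the sum of its positive coefficients. A subset of $\mathcal A$ is *admissible* if the positive support of each of its differences lies in a closed half-circle.

We use two known facts.

**(F1)** Every finite part of a tiling of the plane is contained in a zonogon [dT, Section 4.1].

**(F2)** A finite subset of $\mathcal A$ consists of lifts of vertices of a zonogon if and only if it is admissible. The zonogon needs no train-tracks other than those separating the set. Four vertices with lifts $m$, $m+[u]$, $m+[u']$, $m+[u]+[u']$, where $u'\ne\pm u$, always bound a tile.

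When no two train-tracks have the same direction, (F2) is the description of strongly separated families by Leclerc and Zelevinsky [LZ]. The general case follows by splitting each direction into nearby ones and letting them merge.

Let $v$ be a unit vector, and let $v'$ be $v$ turned by an infinitesimal angle of either sign. A *$v$-path* in a zonogon $Z$ is a path $\gamma$ along which $\det(v',\cdot)$ increases from its minimum on $Z$ to its maximum. Its *front* is the side towards which $v'$ points.

Translate the front by $v$ and fill the gap with rhombi; edges parallel to $v$ produce none. This gives a zonogon $Z_\gamma$, in which the lifts in front have increased by $[v]$. Vertices of $\gamma$ may be assigned to either side. Colours are kept behind $\gamma$.

**(F3)** If the front of $\gamma$ is divided into convex tiled polygons, one of them has its whole back boundary on $\gamma$. To find it, follow $\gamma$ and take the first polygon that is followed up to its top vertex. Thus $\gamma$ can be swept across these polygons one at a time.

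A *zone* of side $s$ is an $s\times s$ square of tiles of $\mathbb L$, with lifts $m+\{a[1]+b[i]:0\le a,b\le s\}$. An *elementary step* takes a family of zones in $Z$ to the corresponding family in $Z_\gamma$, or conversely, where $\gamma$ avoids the interiors of the zones.

**Proposition 5.** *Consider $k$ zones in a zonogon, whose corners satisfy $\|m_l-m_{l'}\|\le N$. At most $C_kN$ elementary steps make all differences $m_l-m_{l'}$ belong to $\mathbb Z[1]+\mathbb Z[i]$. Throughout, each zone stays within distance $C_k$ of its initial position.*

*Proof.* Let $\tau$ be a set of zones. Suppose that, for every vertex $x$ of a zone in $\tau$ and every vertex $y$ of a zone outside $\tau$, some half-circle contains both $v'$ and the positive support of $x-y$. Then adding $[v]$ to the zones in $\tau$ is an elementary step. To see this, add $[v']$ instead, apply (F2), and delete the train-track of direction $v'$.

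Let $I$ be an open arc of directions avoiding $\pm1,\pm i$, with endpoints $u,u'$, on which every $m_l-m_{l'}$ has constant sign. We show how to make all differences vanish on $I$.

The zones are totally ordered by their coefficients on $I$. So, up to a common translation, these coefficients arise from terms "add $[v]$ to $\tau$", with $v\in I$ and $\tau$ in a nested family of at most $k-1$ sets. For each $\tau$, write its vectors as $v_j=\lambda_ju+\mu_ju'$, where $\lambda_j,\mu_j\geq0$ and $\lambda_j+\mu_j\le\sqrt2$. Remove them one at a time. After removing $v_p$, add copies of $[u]$ and $[u']$ to $\tau$ until their numbers reach $\lfloor\sum_{j\le p}\lambda_j\rfloor$ and $\lfloor\sum_{j\le p}\mu_j\rfloor$.

These are elementary steps. Indeed, let $d=x-y$ be positive somewhere on $I$, and take an open half-circle containing its positive support. If an endpoint of this half-circle lies in $I$, then $d$ vanishes on the uncovered part of $I$, hence also on the opposite arc. Rotating the half-circle, we find a closed one which contains both $\bar I$ and the positive support. Our operations only lower coefficients on $I$, never below zero, and raise those at $u,u'$. So this half-circle works throughout.

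The procedure takes $O_k(N)$ steps, moves zones by $O_k(1)$, and multiplies the norms by at most $\sqrt2$.

Now let $B$ consist of $\pm1,\pm i$ and, for each pair $l,l'$, the endpoints of a half-circle containing the positive support of $m_l-m_{l'}$. Apply the procedure to each arc between consecutive points of $B$. Then remove the points of $B\setminus\{\pm1,\pm i\}$ one antipodal pair at a time, by applying it to the arc between their current neighbours. The number of applications depends only on $k$. ∎

## 3 The random-cluster model

We recall the results that we take from the literature, extend the crossing estimates to our setting, and formulate $Z$-invariance for marked points. We use freely the FKG inequality, the domain Markov property, comparison of boundary conditions, and duality [Gri06]. The dual model is the canonical model with colours exchanged.

### 3.1 Known results

**(K1)** *Star–triangle invariance* [DLM, Section 2]. A flip preserves the joint law of the configuration outside the hexagon and of the connections that the hexagon induces between its boundary vertices.

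**(K2)** *Crossings in square grids.* Proposition 6 below holds when the tiling is combinatorially a square grid, with constants depending only on $q$, $\varepsilon$ and the aspect ratio. This is proved in [DLM, Section 3.2], and in [GM] for $q=1$. Any finite piece of a square grid extends periodically; see also [DLM, Section 1.2] on non-periodic grids.

**(K3)** *Rectangular lattices* [DKKMO, Theorem 1.7]. There are $c,C>0$, independent of $\alpha$, with the following property, where $\delta=Cn^{-c}$. The models on $\frac1n\mathbb L(\alpha)$ and $\frac1n\mathbb L$ can be coupled so that, with probability at least $1-\delta$, each loop of either in $B(0,1/\delta)$ is within distance $\delta$ of a loop of the other.

### 3.2 Crossing estimates

**Proposition 6.** *Given $\varepsilon$ and $K\ge1$, there is $c>0$ such that the following holds for large $n$. If a tiling is $\varepsilon$-bounded within distance $n$ of a $Kn\times n$ rectangle, this rectangle has an open crossing in the long direction with probability at least $c$, conditionally on any configuration farther away. The same holds for dual crossings.*

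*Proof.* Let the rectangle be $[0,Kn]\times[-\frac n2,\frac n2]$. Let $\Omega$ be the union of the rhombi meeting $[-\frac n2,Kn+\frac n2]\times[-\frac n3,\frac n3]$, with holes filled. It has $L=O(n)$ boundary edges. Take dual vertices $a,b$ next to $-\frac n8$ and $Kn+\frac n8$.

Consider the event that some open closed path is homotopic to $\partial\Omega$ in $\Omega\setminus\{a,b\}$. It implies the crossing. By (K1), its probability is unchanged by flips preserving $a,b$.

Apply Lemma 4 with $M$ bounded and $L/M\le n/100$. For some $t\in[\frac n{16},\frac n8]$, the curve at distance $t$ from the segment $[a,b]$ stays at distance $c'n$ from all vertices of degree different from $4$. Around each of its points, the tiling is an $\varepsilon$-bounded square grid of size proportional to $n$. By (K2) and FKG, an open circuit follows this curve with probability bounded below. ∎

The following consequences are standard; see [DST] and [DKKMO, Section 2]. Their proofs use only Proposition 6 and monotonicity. They hold in $\varepsilon$-bounded regions, for both colours, and for squares as well as discs.

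**(R1)** An annulus of radii $\ell<L$ contains an open circuit with conditional probability at least $1-C(\ell/L)^c$. This probability is bounded below if $L/\ell$ is bounded away from $1$.

**(R2)** If $L/\ell$ is bounded away from $1$, changing the tiling and the configuration outside $B(x,L)$ changes the probability of any configuration in $B(x,\ell)$ by a bounded factor, which is $1+O((\ell/L)^c)$. In particular, a tiling of the plane with bounded angles has a unique infinite-volume measure $\phi_{\mathsf G}$.

**(R3)** The number of clusters, or of interfaces, crossing a rectangle or annulus of given shape has exponential tails.

**(R4)** Suppose that an open path cuts a box, and that nothing in the box has been revealed on one side of it. On that side, the configuration dominates the free measure of the box. So the paths given by Proposition 6 can be built up to the given path.

### 3.3 Topological types and $Z$-invariance

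Fix disjoint discs $\Delta_1,\dots,\Delta_k$ and primal vertices $y_l\in\Delta_l$, called *marks*. The discs identify the homotopy classes of curves in $\mathbb C\setminus\{y_1,\dots,y_k\}$ for different choices of marks. The *type* $\Theta$ of a configuration records:

- the multiset of free homotopy classes of the loops surrounding at least two, but not all, of the marks;
- for any four marks, and any simple curve surrounding exactly two of them, whether some dual-open closed path is homotopic to it in the complement of these four marks.

Three properties follow from planarity.

**(T1)** The type is unchanged by modifications inside a tiled simple polygon with no mark in its interior, provided that the connections induced on its boundary are preserved.

**(T2)** The type is unchanged when $y_l$ moves along an open path in $\Delta_l$. If an open circuit in $\Delta_l$ surrounds $y_l$, the type depends neither on the configuration nor on the position of $y_l$ inside this circuit.

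**(T3)** If an open circuit surrounds all the discs, the configuration inside it determines the type.

For a zonogon $Z$, let $Z^N$ be obtained by inserting $N$ train-tracks along the front boundary for each of $v=1,-1,i,-i$ in turn. As $N\to\infty$, these zonogons exhaust a tiling of the plane with finitely many angles. We denote its measure by $\phi_Z$.

**Proposition 7.** *Consider marks, or zones containing the marks, with given positions and colours, in a zonogon or in a tiling of the plane with bounded angles. The joint law of $\Theta$ and of the configurations in the zones depends only on their lifts to $\mathcal A$, up to a common translation.*

*Proof.* For two tilings of the same convex polygon, use Lemma 3, (K1) and (T1).

Any two zonogons can be extended to the same polygon, with matching lifts, by inserting train-tracks along their boundaries. So let $Z'$ be obtained from $Z$ by one such insertion. Then $(Z')^N$ tiles the same polygon as $Z^N$ with one such insertion, and the two free measures give the same law. By (R1), (R2) and (T3), these laws converge to those under $\phi_{Z'}$ and $\phi_Z$.

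The same limiting argument, with (F1), handles tilings of the plane. ∎

## 4 The effect of a single train-track

We show that inserting a train-track acts, to first order, as a translation by a vector depending only on its direction. The statement is in Section 4.1, the main tool in Section 4.2, and the proof in Section 4.3.

### 4.1 Statement of the result

Fix $0<\rho<\eta/100$, and let $s$ be an even integer within distance $2$ of $\eta n$. Let $Z$ have $k$ zones of side $s$, each well inside one of the discs. For a cluster $C$ in a zone, with coordinates taken from the lower left corner, set
$$e_\nu(C)=\max_{x\in C}\langle x,\nu\rangle,\qquad\nu\in\{\pm1,\pm i\}.$$
The vector $e(C)\in\mathbb R^4$ describes the bounding box of $C$.

Let $f$ be a smooth function on $(\mathbb R^4)^k$, supported where each box has sides at least $\rho$ and lies in the central third of $[0,\eta]^2$. Let $\Phi$ be the indicator of an event determined by $\Theta$. Define
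$$F(Z,f)=\phi_Z\Big[\sum_{C_1,\dots,C_k}f\big(\tfrac1ne(C_1),\dots,\tfrac1ne(C_k)\big)\,\Phi\Big].$$
Here $C_l$ runs over the clusters in zone $l$, and $\Phi$ is computed with marks $y_l\in C_l$. The clusters which contribute are called *nails*. By Proposition 7, $F$ depends only on the lifts of the zones.

Given a $v$-path, let $f^D$ be the function which translates the clusters in front of it by $D\in\mathbb C$ before evaluating $f$. We write $\tilde O(x)$ for $O(x)$ times a power of $\log n$. Constants may depend on $q,k,\eta,\rho$ and the $C^2$ norm of $f$, but not on $Z$, $v$ or $\Phi$.

**Theorem 8.** *There are $c>0$ and vectors $D_n(v)=\tilde O(1)$, depending only on $q,n,v$, such that*
$$F(Z_\gamma,f^{D_n(v)})=F(Z,f)+O(n^{-1-c})$$
*for every $v$-path $\gamma$ avoiding the interiors of the zones. Moreover $D_n(iv)=iD_n(v)$, $D_n(i)=i$, and $\operatorname{Im}D_n(v)\ge0$ when $\arg v\in[\frac\pi4,\frac{3\pi}4)$.*

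If $D_n(v)=v$, this says that a test function fixed in the plane does not notice the new train-track.

### 4.2 Clusters avoiding a half-plane

The results here are in the spirit of Kesten's incipient infinite cluster [Kes] and of its half-plane version in [DKKMO]. We work in $\mathbb L$, possibly with one row replaced by rhombi of angle in $[\frac\pi4,\frac{3\pi}4]$. We use integer coordinates and write $\Lambda_\ell=[-\ell,\ell]^2$. All radii exceed a large constant.

Let $X\subset\Lambda_r$, and let $Y$ avoid the interior of $\Lambda_L$. Let $U$ be a set of vertices which, in $\Lambda_L\setminus\Lambda_r$, contains $\{\langle x,\nu\rangle\ge1\}$ and is contained in $\{\langle x,\nu\rangle\ge0\}$. Let $\mathcal K$ be the union of the clusters joining $X$ to $Y$ and avoiding $U$, and set $E=\{\mathcal K\neq\emptyset\}$. For $r\le\ell\le L/10$, define

- $E_X$: some cluster joins $X$ to $\partial\Lambda_{4\ell}$ and avoids $U\cup\partial\Lambda_{5\ell}$;
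- $E_Y$: some cluster joins $Y$ to $\Lambda_{7\ell}$ and avoids $U\cup\Lambda_{6\ell}$.

Call an annulus *simple* if the configuration restricted to it has exactly one crossing cluster.

**Lemma 9.** *Let $P$ be the measure conditioned on any configuration outside $\Lambda_{10\ell}\setminus\Lambda_\ell$. Then, with uniform constants,*
$$P(E,\ \Lambda_{9\ell}\setminus\Lambda_{2\ell}\text{ is simple})\ge cP(E),\qquad P(E)\asymp P(E_X\cap E_Y).$$

*Proof.* Say $\nu=i$. Let $K$ be the union of the clusters meeting $U$. Let $\mathcal D$ be the event that $K$ contains no open path of diameter at least $\ell/100$ in $\Lambda_{9\ell}\setminus\Lambda_{2\ell}$. This event is decreasing, and $P(\mathcal D)\ge c$.

Given $K$, the rest of the configuration has the random-cluster law $P_K$ on the graph with $K$ removed. For a connection event $I$, the number $P_K(I)$ is a decreasing function of the original configuration.

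Let $\mathcal N$ be the event that all open paths outside $K$ crossing $\Lambda_{4\ell}\setminus\Lambda_{3\ell}$ or $\Lambda_{8\ell}\setminus\Lambda_{7\ell}$ are connected within $\Lambda_{9\ell}\setminus\Lambda_{2\ell}$. We claim that on $\mathcal D$, for every increasing event $I$,
$$P_K(I\cap\mathcal N)\ge cP_K(I).\tag{1}$$

First add to $I$, by FKG, a fine connected open net in the part of $\Lambda_{8.2\ell}\setminus\Lambda_{2.8\ell}$ at depth at least $\ell/40$ below the axis. This region is at distance at least $\ell/100$ from $K$, so the cost is a constant. The net catches every crossing which reaches depth $\ell/10$.

Any other crossing traverses horizontally one of the four rectangles $\pm[3\ell,4\ell]\times[-\frac\ell{10},1]$ and $\pm[7\ell,8\ell]\times[-\frac\ell{10},1]$. In each of them, reveal the highest open crossing outside $K$, if there is one. Away from the ends of the rectangle, each vertex of $K$ is joined to $U$ by a short path avoiding this crossing, and therefore lies above it.

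By (R4) and FKG, at constant cost we can join each of these highest crossings to depth $\ell/5$, through the middle of its rectangle. The new path meets the net and every lower crossing. This proves (1).

On $E\cap\mathcal D\cap\mathcal N$ the annulus is simple. By (1) and FKG, this event has probability at least $c\,P[P_K(X\leftrightarrow Y)1_{\mathcal D}]\ge c'P(E)$. Similarly,
$$P(E)\ge c\,P\big[P_K(X\leftrightarrow\partial\Lambda_{4\ell})\,P_K(Y\leftrightarrow\Lambda_{7\ell})\,1_{\mathcal D}\big]\ge c'P(E_X)P(E_Y).$$
By (R2), the last product is comparable to $P(E_X\cap E_Y)$.

For the reverse bound, condition on all edges outside $\Lambda_{5\ell}\setminus\Lambda_{4\ell}$ and $\Lambda_{7\ell}\setminus\Lambda_{6\ell}$. On $E$, some vertex of $X$ joined to $\partial\Lambda_{4\ell}$, and some vertex of $Y$ joined to $\Lambda_{7\ell}$, are not connected to $U$. This event is decreasing in the remaining edges. Adding a dual circuit in each of the two annuli costs a constant and yields $E_X\cap E_Y$. ∎

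**Lemma 10.**

1. *Condition on $E$ and on the configuration outside $\Lambda_L$. For $r'\ge r$, there is a simple annulus in $\Lambda_L\setminus\Lambda_{r'}$ with probability at least $1-C(r'/L)^c$.*
2. *Under this conditioning, the law of $\mathcal K\cap\Lambda_r$ changes by at most $C(r/L)^c$ in total variation when the tiling, the configuration, $U$ and $Y$ are changed outside $\Lambda_L$.*
3. *On $\mathbb L$, let $\pi(\ell,L)$ be the probability that the configuration restricted to $\Lambda_L\setminus\Lambda_\ell$ has a crossing cluster avoiding $\{\langle x,\nu\rangle\ge0\}$. Then $\pi(\ell,L)\le C(\ell/L)^2$.*

*Proof.* Point 1 follows from Lemma 9 applied to disjoint annuli.

For Point 2, let $\iota$ and $\xi$ be configurations inside $\Lambda_\ell$ and outside $\Lambda_{10\ell}$. Lemma 9 and (R2) give
$$\phi(\iota\cap E\mid\xi)\asymp\phi(\iota\cap E_X)\,\phi(E_Y\mid\xi).$$
So the conditional laws of $\iota$ are comparable for all outside data.

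Take two sets of data outside $\Lambda_{100\ell}$. We can then couple the configurations outside $\Lambda_\ell$ so that, with probability at least $c$, they agree on $\Lambda_{10\ell}\setminus\Lambda_\ell$ and $\Lambda_{9\ell}\setminus\Lambda_{2\ell}$ is simple. In that case all connections across this annulus use one cluster. The boundary conditions on $\Lambda_\ell$ are then the same, and so is the constraint imposed there by $E$. Hence the two laws of $\mathcal K\cap\Lambda_r$ coincide.

If $\delta(\ell)$ is the largest total variation distance for data outside $\Lambda_\ell$, we get $\delta(100\ell)\le(1-c)\delta(\ell)$. This proves Point 2.

For Point 3, say $\nu=i$. Take $X=\{0\}$, $Y=\partial\Lambda_L$, and let $U$ be the open upper half-plane together with the negative real axis. Then $E$ says that $0$ is the leftmost highest vertex of a cluster reaching distance $L$. Translation invariance, (R1) and (R3) give $\phi(E)\asymp L^{-2}$.

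Closing clusters with dual circuits, as at the end of Lemma 9, gives $\phi(E_X)\ge c\ell^{-2}$ and $\phi(E_Y)\ge c\,\pi(6\ell,2L)$. Since $\phi(E)\ge c\,\phi(E_X)\phi(E_Y)$, the bound follows. ∎

### 4.3 Proof of Theorem 8

**Reduction to one zone.** By (F3), sweep $\gamma$ to the front boundary, treating each zone as one polygon. Crossing a single rhombus does not change the lifts of the zones, and at the end these lifts are those of $Z$. So it suffices to study the passage across one zone. The case $v=i$ is a relabelling. By rotation, assume $v=e^{i\alpha}$ with $\alpha\in[\frac\pi4,\frac{3\pi}4)$.

Sweep the zone row by row. At time $j\in\{0,\dots,s\}$ we see a grid with horizontal lines $0,\dots,s+1$. Its rows are made of squares, except that the row between lines $j$ and $j+1$ has angle $\alpha$. Let $\phi_j$ be the corresponding measure. From time $j$ to time $j+1$ we retile a hexagon $S_j$, made of two rows and one rhombus, whose interior vertices lie on line $j+1$.

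We use the integer coordinates of this grid. For a test function $g$ and a cluster $C$ of this zone, let $\Psi_g(C)$ be the sum of $g\,\Phi$ over the nails of the other zones. Set
$$G_j(g)=\phi_j\Big[\sum_C\Psi_g(C)\Big].$$
The zone starts at line $1$ at time $0$, and at line $0$ at time $s$. So we need to find $d\in\mathbb C$ such that
$$G_s(f)=G_0(f^d)+O(n^{-1-c}),\tag{2}$$
where only this zone is shifted. Then $D_n(v)=d+i$.

Put $h=\log^2n$. By (R3), we may discard configurations in which another zone has more than $h$ nails, so that $\Psi_g=\tilde O(1)$. Events of superpolynomially small probability are ignored below.

**A coupling.** Given $\omega_j\sim\phi_j$, sample $\omega_{j+1}\sim\phi_{j+1}$ conditionally on having the same configuration outside $S_j$ and the same connections through $S_j$. This is possible by (K1). Connections between vertices off line $j+1$ are preserved, so a cluster $C^0$ of $\omega_0$ can be followed in time as $C^j$. On lines above $j$, it has the same vertices as $C^0$. By (T1) and (T2), $\Phi$ does not change.

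We claim that, away from the boundary of the zone, every cluster of diameter greater than $h$ can be followed in this way, and
$$C^j\text{ and }C^0\text{ are within distance }h\text{ of each other.}\tag{3}$$

Call a vertex $z$ of line $b$ a *sprout* if, in $\omega_b$, it has a single open edge, going down to its *parent*. The states "isolated", "sprout to the left" and "sprout to the right" induce the same connections, and have weights $q,\sqrt q,\sqrt q$. So each sprout state has conditional probability at most $\frac13$. A chain of $p$ successive sprouts from a given vertex thus has probability at most $(2/3)^p$. We may assume that no chain has length $h/4$.

Suppose that $z$ is neither isolated nor a sprout in $\omega_b$. Either it has an open edge to line $b+1$, or it joins two vertices of line $b-1$. In the second case these two vertices were already joined through $S_{b-1}$, so they had open edges to line $b$ in $\omega_{b-1}$. In both cases $z$ is within distance $2$ of a vertex of the original cluster.

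Following parents, we see that $C^j$ lies within distance $h$ of $C^0$. We also see that a cluster born as an isolated vertex gains only sprouts, and stays of diameter less than $h$. The time-reversed chain has the same description, so (3) follows.

**Nearly extremal vertices.** Fix $\nu$, and let $T_m(C)$ be the set of $x\in C$ with $\langle x,\nu\rangle\ge e_\nu(C)-m$. Summing over clusters of diameter at least $\rho n/2$ in the central half of the zone, we have
$$\phi_0\Big[\sum_C|T_m(C)|\Big]\le Cm^2,\qquad\phi_0\Big[\sum_C|T_m(C)|\,1_{\{\operatorname{diam}T_m(C)\ge L\}}\Big]\le\frac{Cm^3}L.\tag{4}$$

The first bound follows from Lemma 10.3 and (R2), by summing over $x$. For the second, suppose that $x,y\in T_m(C)$ are at distance of order $t\gg m$. There are $O(t/m)$ boxes of size $m$ which can contain $y$. The event of Lemma 10.3 occurs around both points between scales $m$ and $t$, and around the pair between scales $t$ and $n$. By (R2), the contribution is at most
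$$Cn^2\,\frac tm\Big(\frac mt\Big)^4\Big(\frac tn\Big)^2=\frac{Cm^3}t .$$
It remains to sum over dyadic $t\ge L/2$.

**Three sums.** Let $R$ be an even integer of order $n^{c_1}$, with $c_1>0$ small. The *tip* of $C$ is the lowest, then leftmost, maximizer of $\langle\cdot,\nu\rangle$. At time $j$, consider the following events for $C$:

- $A^0$: all maximizers lie on line $j$;
- $A^1$: all maximizers lie on line $j+1$;
- $A^*$: the tip lies on line $j+R$.

For $o\in\{0,1,*\}$, put
$$S^o_\nu(g)=\sum_j\phi_j\Big[\sum_C\Psi_g(C)\,1_{A^o}\Big].$$
By (3), each $A^o$ holds for $C^j$ at no more than $Ch|T_{3h}(C^0)|$ times $j$. So $S^o_\nu(g)=\tilde O(1)$ by (4).

Suppose that $\operatorname{diam}T_{3h}(C^0)<R/2$. If the tip of $C^j$ or of $C^0$ lies on line $j+R$, then $T_{3h}(C^0)$ lies above line $j+R/2$. By (3), the two tips then coincide. So $A^*$ holds for exactly one $j$. As $\Psi_g(C^j)=\Psi_g(C^0)+\tilde O(1/n)$, the bounds (4) give
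$$S^*_\nu(g)=G_0(g)+\tilde O(1/R).\tag{5}$$

**Comparison of the sums.** Decompose the three sums according to the primal vertex $p$ of line $j$ for which the tip is $p$, $p+1+i$ or $p+iR$, respectively. Take $p-2R\nu$ as origin, and apply Section 4.2 with
$$r=R^4,\qquad X=\Lambda_{4R},\qquad Y=\partial\Lambda_{\rho n/4},\qquad U=\{\langle x,\nu\rangle\ge0\}\setminus\Lambda_r .$$

If a cluster contributing to one of the sums meets $U$, then $\operatorname{diam}T_{4R}(C^0)\ge r/2$. By (4), such clusters contribute $\tilde O(1/R)$ in total. The others lie in $\mathcal K$, and their maximizers can be read from their intersection with $\Lambda_r$. Also $\phi_j(E)\le C(r/n)^2$, by (3) and Lemma 10.3.

Given $E$, there is a simple annulus between radii $n^{1/3}$ and $n^{2/3}$, except with probability $O(n^{-c})$. When there is one, $\mathcal K$ is a single cluster. Moreover, $\mathcal K\setminus\Lambda_{n^{2/3}}$ is determined by the configuration outside $\Lambda_{n^{1/3}}$. So is $\Phi$, by (T1) with the mark placed outside the annulus. Therefore $\Psi_g(\mathcal K)$ is a function of that outside configuration, up to $\tilde O(n^{-1/3})$.

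Condition on this configuration and on $E$. By Lemma 10.2, the probability of $A^o$ with the prescribed tip is $\sigma^o+O(n^{-c})$. By translation, $\sigma^o$ depends only on $q,n,\alpha,\nu$. Summing over the $O(n^2)$ pairs $(j,p)$ gives
$$S_\nu^o(g)=\sigma^oW(g)+\tilde O(R^{-1}+R^8n^{-c}),$$
with $W(g)$ independent of $o$. Choose $c_1$ so that the error is $\tilde O(1/R)$.

Apply this once with $k=1$, $\Phi=1$, and a fixed $g\ge0$ for which $G_0(g)$ is bounded below. By (5), we find $\sigma^*>0$ and $\kappa^o_\nu:=\sigma^o/\sigma^*=\tilde O(1)$. Consequently, in every situation,
$$S^o_\nu(g)=\kappa^o_\nu\,G_0(g)+\tilde O(1/R),\qquad o\in\{0,1\}.\tag{6}$$

**Conclusion.** Removing line $j+1$ from $C^j$ and from $C^{j+1}$ gives the same set. This removal lowers $e_\nu$ by $1$ if all maximizers lie on that line, and leaves it unchanged otherwise. Taylor's formula, summed over $j$, yields
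$$G_s(f)-G_0(f)=\frac1n\sum_\nu\big(S^0_\nu-S^1_\nu\big)(\partial_\nu f)+\tilde O(n^{-2}),$$
where $\partial_\nu$ is the derivative in the variable $e_\nu$. By (6), the right-hand side equals
$$\frac1n\sum_\nu(\kappa^0_\nu-\kappa^1_\nu)\,G_0(\partial_\nu f)+\tilde O\Big(\frac1{nR}\Big).$$

Rotation by $\pi$ reverses the sweep and exchanges $A^0$ for $\nu$ with $A^1$ for $-\nu$. Since $G_s(g)=G_0(g)+\tilde O(1/n)$, equation (6) gives $\kappa^0_\nu=\kappa^1_{-\nu}+\tilde O(1/R)$. Thus opposite sides of the box move together.

For $\nu=i$, the event $A^1$ holds for exactly one $j$, so $\kappa^1_i=1+\tilde O(1/R)$. Hence (2) holds with
$$d=\kappa_1^0-\kappa_1^1+i(\kappa^0_i-1).$$
Finally, $\operatorname{Im}D_n(v)=\kappa_i^0\ge0$. ∎

## 5 Universality

We first prove universality of topological types, and then recover loops and crossings from them.

### 5.1 Statement for topological types

Fix distinct points $x_1,\dots,x_k$ and disjoint discs centred at them. Dilate the picture by $n$, and take marks at bounded distance from the points $nx_l$.

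**Theorem 11.** *The total variation distance between the laws of $\Theta$ under $\phi_{\mathsf G}$ and $\phi_{\mathbb L}$ tends to $0$ as $n\to\infty$, uniformly over $\varepsilon$-bounded graphs $\mathsf G$.*

### 5.2 Proof of Theorem 11

The first lemma creates the zones. Its constants do not depend on $\eta$ or $\rho$.

**Lemma 12.** *There is a zonogon $Z$ with zones of side $s$, within distance $O(\eta n)$ of the points $nx_l$, such that $\|m_l-m_{l'}\|=O(n)$. With marks at the centres of the zones, the law of $\Theta$ under $\phi_Z$ is within $O(\eta^c)$ of its law under $\phi_{\mathsf G}$.*

*Proof.* By (F1) and Proposition 7, replace $\mathsf G$ by a zonogon containing a large piece of it. The marks are at graph distance $O(n)$ from each other.

For $v\in\{1,i\}$, construct the *steepest* $v$-path through a vertex by choosing, in both directions, the edge most transverse to $v$. Inside the discs, its edges make an angle of at least $\varepsilon/2$ with $\pm v$.

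Insert $s$ parallel train-tracks along the steepest path $\gamma$ through one mark. We claim that this changes the law of $\Theta$ by $O(\eta^c)$. Taking maxima and minima of the steepest paths through all marks, we get $v$-paths $\gamma=\gamma_0\le\gamma_1\le\dots\le\gamma_k$ such that each mark in front of $\gamma$ lies on one of them. Insertion along any $\gamma_j$ gives a tiling which is $\frac\varepsilon2$-bounded in slightly smaller discs.

When the new train-tracks follow $\gamma_j$, move the marks of $\gamma_j$ from their front to their back. This is a displacement by $s$, which costs $O(\eta^c)$ by (R1) and (T2). Then replace $\gamma_j$ by $\gamma_{j+1}$, which does not change the lifts of the marks. In the end all marks are behind, and have their original lifts. This proves the claim.

At each mark, perform this insertion for $v=1$ and then for $v=i$. The second path follows the horizontal segment created by the first, so a zone appears. A later steepest path can only cross a zone along a straight line, and insertion there enlarges it. Finally move the marks to the centres, at cost $O(\eta^c)$. ∎

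Next we pass from marks to nails. Choose a smooth $f_0\ge0$, supported on boxes with sides at least $\rho$ within distance $3\rho$ of the centre of the zone, such that
$$a_n=\phi_{\mathbb L}\Big[\sum_Cf_0\big(\tfrac1ne(C)\big)\Big]$$
is bounded below. This is possible by (R1). Let $f$ be the product of $k$ copies of $f_0$.

Except with probability $O((\rho/\eta)^c)$, each zone contains an open circuit around its central ball of radius $\sqrt{\rho\eta}\,n$. Then $\Theta$ does not depend on what happens in these balls, by (T2). So (R2) gives
$$a_n^{-k}F(Z,f)=\phi_Z[\Phi]+O\big((\rho/\eta)^c\big)+o(1),\tag{7}$$
where the marks on the right are at the centres. Shifting the nails by $o(n)$ only affects the term $o(1)$.

**Proposition 13.** *We have $\sup_v|D_n(v)-v|\to0$.*

*Proof.* Suppose that this fails along a sequence $v=e^{i\alpha_n}$ with $\alpha_n\in[\frac\pi4,\frac{3\pi}4)$, and write $D=D_n(v)$.

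For a triple $x$ of distinct points, let $P_{\mathsf G}(x)$ be the probability that some loop surrounds $nx_1$ and $nx_2$ but not $nx_3$. On $\frac\pi4$-bounded graphs, Proposition 6 gives $P_{\mathsf G}(x)\ge c_0$ whenever $x_1-x_2$ and $x_3-x_2$ are orthonormal.

Call *distortion* of a linear map $M$ the ratio $K$ of its singular values. Choosing the two vectors along the singular directions, (R1) gives
$$P_{\mathsf G}(Mx)\le CK^{-c}+o(1).\tag{8}$$
Fix $K$ such that $CK^{-c}<c_0$.

Let $M_t$ be the real-linear map fixing $1$ and sending $v$ to $(1-t)v+tD$. Let $t_n$ be the first $t\le1$ at which its distortion is $K$, or $1$ if there is none. Along a subsequence, $M_{t_n}$ converges to an invertible map $M$ of positive determinant.

Start from $\mathbb L(\alpha_n)$. As in Lemma 12, insert a band of $s$ square rows at each point $nx_l$, and choose a zone in each band. Now delete the rows of angle $\alpha_n$ between the bands, one at a time and at proportional rates in the two gaps, until a fraction $t_n$ has gone.

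By Theorem 8, each deletion preserves $F$ up to $O(n^{-1-c})$, provided that the test functions above the deleted row move by $D$ relative to their zones. We keep them centred, up to $\tilde O(1)$, by sliding zones along their bands and inserting square rows. This is possible because $\operatorname{Im}D\ge0$. The zones then follow $nM_tx$, up to translation and an error $O(\eta n)$. The total number of steps is $O(n)$.

By (7), $P_{\mathbb L(\alpha_n)}(x)$ and $P_{\mathsf G'}(Mx)$ differ by a quantity which vanishes as $n\to\infty$, then $\rho\to0$, then $\eta\to0$. Here $\mathsf G'$ is the final tiling, which is $\frac\pi4$-bounded. By (8), $M$ cannot have distortion $K$. So $t_n=1$ for large $n$, and Proposition 7 lets us take $\mathsf G'=\mathbb L$.

Macroscopic loops stay away from the marks with high probability. Hence (K3) gives $P_{\mathbb L}(x)=P_{\mathbb L}(Mx)+o(1)$ for every $x$. Iterating and using (8), we see that the powers of $M$ have bounded distortion. As $M$ fixes $1$ and has positive determinant, it is the identity. Thus $D-v\to0$, a contradiction. ∎

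*Proof of Theorem 11.* Take $Z$ from Lemma 12, and apply the $O(n)$ elementary steps of Proposition 5. The zones move by $O(1)$. Keep the test function $f$ fixed in the plane. By Theorem 8, Proposition 13 and (R3), each step changes $F$ by
$$O\big(n^{-1}|D_n(v)-v|+n^{-1-c}\big)=o(1/n).$$
At the end, the zones have the lifts of zones in a translate of $\mathbb L$. Apply (7) at both ends, and move the marks back to the points $nx_l$. We obtain
$$|\phi_{\mathsf G}[\Phi]-\phi_{\mathbb L}[\Phi]|\le C\eta^c+C(\rho/\eta)^c+o(1),$$
uniformly in $\mathsf G$ and $\Phi$. Let $n\to\infty$, then $\rho\to0$, then $\eta\to0$. ∎

### 5.3 Loops and crossings: proof of Theorem 1

Rescale by $1/n$, and place marks next to the points of $\delta\mathbb Z^2\cap[-\frac1\delta,\frac1\delta]^2$. If $\delta=\delta_n$ tends to $0$ slowly enough, Theorem 11 gives a coupling in which the two types agree with probability tending to $1$. We show that this coupling has the required properties.

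**Lemma 14.** *Let $\mathcal R$ be a rectangle, and $J$ a vertical slab of a slightly taller rectangle. Let $\gamma$ be an open left–right crossing of $\psi(\mathcal R)$, found without revealing anything above it. Except with probability $o(1)$, if $\gamma$ exists, it is joined inside $\psi(J)$ to an open circuit which surrounds a mark and is smaller than any prescribed size. The same holds for dual paths.*

*Proof.* Take $N$ disjoint vertical segments in $J$, and fix $\beta>0$ small in terms of $N$, $J$ and $\psi$. Follow the image of each segment downwards, until the first point $p$ at distance $\beta$ from $\gamma$. The balls $B(p,4\beta)$ are disjoint and lie in $\psi(J)$.

By (R4), each of them contains, with conditional probability at least $c$, an open circuit in $B(p,\beta)\setminus B(p,\beta/2)$ joined to $\gamma$. This circuit surrounds a mark once $\delta$ is small. The probability of failure is at most $(1-c)^N$, and $N$ is arbitrary. ∎

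**Crossings.** Suppose that one configuration $\omega$ has an open crossing of $\mathcal Q_t$, while the other, $\omega'$, has none of $\mathcal Q_{t'}$. Then $\omega'$ has a dual top–bottom crossing of $\mathcal Q_{t'}$. Slightly thicken the two quadrilaterals into discs $H$ and $V$, which cross like a plus sign.

Apply Lemma 14 to extremal crossings in each of the four ends. We obtain four marks. In their complement, $\omega$ has an open closed path homotopic to $\partial H$, and $\omega'$ has a dual closed path homotopic to $\partial V$. As the types agree, $\omega$ also has such a dual path.

The curves $\partial H$ and $\partial V$ have geometric intersection number $4$, since each bigon between them contains a mark. But open and dual-open paths are disjoint. This contradiction proves Point 2.

**Loops.** Fix a small $r>0$. With probability tending to $1$, every arc of a loop in $B(0,2/r)$ with diameter $r$ has a *cross-cut*. By this we mean a simple path between two marks, within distance $O(r)$ of the arc, which meets the loop exactly once, on this arc.

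Indeed, the arc crosses one of finitely many fixed rectangles of size comparable to $r$. By (R3), the number of interfaces crossing such a rectangle is tight. The $j$-th lowest one can be found without revealing anything above the open or dual-open path bordering it from above. Apply Lemma 14 to this path, and symmetrically from the top. This attaches a circuit around a mark to each side of the arc, which gives the cross-cut.

Let $\ell$ be a loop in $B(0,2/r)$ of diameter at least $Cr$. By the cross-cuts, it surrounds at least two marks, and not all of them. We claim that $\ell$ is within distance $O(r)$ of a curve depending only on its homotopy class.

In the universal cover of the punctured grid region, the grid cells form a tree. A lift of $\ell$ is a periodic walk on this tree, with an axis $g\simeq\mathbb Z$ determined by the homotopy class. Project the walk to $g$, and let $\mu(u)$ be the running maximum of the projection at time $u$.

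Take an arc of diameter $r$ containing $\ell(u)$, and lift its cross-cut. This lift separates the two ends of $g$, so its cells meet $g$ in an interval $[p,p']$. All cells projecting beyond $p'$ lie on its forward side. Before meeting the cross-cut, the projected walk therefore stays at most $p'$.

It follows that $\mu(u)$ belongs to the subtree of cells met by the arc and its cross-cut. So the cell $\mu(u)$ is within distance $O(r)$ of $\ell(u)$. Since $\mu$ runs monotonically along the axis, the claim follows.

Finally, match loops of the two configurations having the same oriented homotopy class. A cross-cut of a loop is met by every homotopic loop, so the partner of a large loop in $B(0,1/r)$ is large and stays in $B(0,2/r)$. By the claim, the two are within distance $O(r)$. As $r$ is arbitrary, this proves Point 1. ∎

**Remark 15.** Theorem 8 makes no assumption on the angles outside the zones. Bounded angles are used only for the crossing estimates on $\mathsf G$, and to ensure that $O(n)$ train-tracks separate the marks. We have not treated graphs with arbitrarily flat rhombi, nor interfaces in domains with boundary conditions.
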